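# Kropholler's conjecture holds for pro-p groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a finitely generated pro-$p$ group and $C$ any closed subgroup. We prove that if a non-zero class in $H^1(G,\mathbb F_p[[G/C]])$ restricts to zero on $C$, then $G$ splits over a subgroup commensurable with a subgroup of $C$. This is the pro-$p$ form of Kropholler's conjecture. Our main theorem also gives Stallings' theorem relative to any family of subgroups, and the Kropholler–Roller splitting theorem for pro-$p$ Poincaré duality groups.

## 1. Introduction

Throughout, $k=\mathbb F_p$. Subgroups of pro-$p$ groups are closed and maps are continuous. A pro-$p$ group $G$ *splits over* $E$ if it is an amalgamated free pro-$p$ product $A\amalg_E B$ with $A\ne G\ne B$, or a pro-$p$ HNN extension $\mathrm{HNN}(A,E,t)$. Here $A,B,E$ are subgroups of $G$. A subgroup is *elliptic* if it is conjugate into a vertex group. A cohomology class *vanishes on* a subgroup if its restriction to that subgroup is zero.

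### The problem

Stallings [St] proved that a finitely generated discrete group $\Gamma$ with $H^1(\Gamma,\mathbb F_2[\Gamma])\neq0$ splits over a finite subgroup. Kropholler's conjecture (see [NS]) extends this to arbitrary subgroups $C$. In cohomological form, it says that if a non-zero class in $H^1(\Gamma,\mathbb F_2[\Gamma/C])$ vanishes on $C$, then $\Gamma$ splits over a subgroup commensurable with a subgroup of $C$.

We settle the corresponding problem for pro-$p$ groups, where the minimal cuts used in the discrete theory are not available. We make no claim about discrete groups.

### Previous results

Korenev [Ko] defined the ends of a pro-$p$ group using $H^1(G,k[[G]])$ and pointed out the lack of a Stallings theorem. Weigel [We] proved a partial structure theorem. For finitely generated pro-$p$ groups, the main splitting theorems are the following.

* Herfort and Zalesskii [HZ]: a virtually free group is the fundamental group of a finite graph of finite $p$-groups.
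* Weigel and Zalesskii [WZ]: a group that is virtually a non-trivial free product splits over a finite subgroup.
* Chatzidakis and Zalesskii [CZ]: a group acting on a pro-$p$ tree without a global fixed point splits over an edge stabilizer.

Wingberg's preprint [Wi] states that a group with infinitely many ends is virtually a free product. Together with [WZ], this is the case $C=1$, so I do not claim that case as a new statement. However, [WZ] still describes the pro-$p$ Stallings theorem as missing, and I could not verify the step in [Wi, Lemma 1.11] that identifies a quotient module from the isomorphism type of the submodule. No result of [Wi] is used here.

I know of no earlier general theorem that produces splittings of pro-$p$ groups over infinite subgroups from cohomology.

### New results

**Theorem A.** *Let $G$ be a finitely generated pro-$p$ group acting on a profinite space $\Omega$. Let $\xi\in H^1(G,k[[\Omega]])$ vanish on the stabilizer of every point of $\Omega$. Let $L\le G$ be a subgroup on which $\xi$ does not vanish. Then $G$ splits over a subgroup $E$ in such a way that:*

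1. *an open subgroup of $E$ fixes a point of $\Omega$;*
2. *every subgroup on which $\xi$ vanishes is elliptic;*
3. *$L$ is not elliptic.*

Take $\Omega=G/C$ and $L=G$, and conjugate the splitting. This gives the conjecture, with no restriction on $C$.

**Corollary B (pro-$p$ Kropholler conjecture).** *Let $C$ be a subgroup of a finitely generated pro-$p$ group $G$. If a non-zero class in $H^1(G,k[[G/C]])$ vanishes on $C$, then $G$ splits over a subgroup $E$ with $|E:E\cap C|<\infty$, and $C$ is elliptic.*

Conversely, every splitting over $E$ gives such a class for $C=E$ (Lemma 2.2). So these classes detect exactly which groups split.

The next result is the pro-$p$ form of Swarup's theorem [Sw].

**Corollary C (relative Stallings theorem).** *Let $\mathcal H$ be any family of subgroups of a finitely generated pro-$p$ group $G$. Then $G$ splits over a finite subgroup with all members of $\mathcal H$ elliptic if and only if some non-zero class in $H^1(G,k[[G]])$ vanishes on all members of $\mathcal H$.*

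**Theorem D (pro-$p$ Kropholler–Roller theorem).** *Let $G$ be a pro-$p$ $PD^n$ group, $n\ge2$, and let $S\le G$ be a $PD^{n-1}$ group. Suppose that $\operatorname{cd}(S\cap gSg^{-1})\ne n-2$ for all $g\in G$. Then $G$ splits over a subgroup commensurable with $S$.*

The discrete version is due to Kropholler and Roller (see [KR] and [CaZ, Theorem 5.1]). The pro-$p$ version was reported to fail in [CaZ, Example 5.2], but that example does not satisfy the hypothesis (Remark 7.1).

As a by-product, Section 6 proves the converse of the accessibility criterion of [CZ] and [Wk].

### Method

We use the key idea of [CZ, Lemma 4.1 and Theorem 4.2]. There $G$ acts on a tree. For an open normal subgroup $U$, the vertex stabilizers in $U$ generate a subgroup $\widetilde U$, and $G/\widetilde U$ is virtually free. One splits these quotients by [HZ] and passes to a limit.

We have no tree, so we define $\widetilde U$ from the cohomology class. The main point is that $U/\widetilde U$ is still free. We prove this by examining a minimal subgroup that carries a given class in $H^2$.

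## 2. Preliminaries

Modules are profinite left $k[[G]]$-modules unless stated otherwise, and $H^i(G,M)=\operatorname{Ext}^i_{k[[G]]}(k,M)$. Thus $H^1(G,M)$ is the group of derivations, $\delta(gh)=\delta(g)+g\delta(h)$, modulo the inner derivations $g\mapsto(g-1)x$. The family of subgroups on which a class vanishes is closed under conjugation and under taking subgroups.

A pro-$p$ group $P$ is free, possibly trivial, if and only if $H^2(P,k)=0$. We write $\Phi(P)$ for the Frattini subgroup. See [RZ] for these standard facts.

### Permutation modules

A profinite $G$-space $\Omega$ is the inverse limit of its finite quotient $G$-sets $\Omega_i$, and $k[[\Omega]]=\varprojlim k[\Omega_i]$.

**Lemma 2.1.** *Let $H$ be a subgroup of a pro-$p$ group $G$ acting on $\Omega$.*

(a) *A class in $H^1(H,k[[\Omega]])$ is zero if its image in every $H^1(H,k[\Omega_i])$ is zero.*

(b) *If $H$ fixes a point of every $\Omega_i$, then it fixes a point of $\Omega$.*

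(c) *Suppose $H$ acts trivially on a finite quotient $\Omega_0$, and some $x\in k[[\Omega]]^H$ has non-zero image in $k[\Omega_0]$. Then $H$ fixes a point of $\Omega$.*

(d) *If $H$ is finite and $\eta\in H^1(H,k[[\Omega]])$ vanishes on every point stabilizer $H_\omega$, then $\eta=0$.*

(e) *If all $G$-orbits in $\Omega$ are infinite and $H$ is open, then $k[[\Omega]]^H=0$, and no non-zero class in $H^1(G,k[[\Omega]])$ vanishes on $H$.*

*Proof.* Parts (a) and (b) hold because an inverse limit of non-empty finite sets is non-empty. For (a), use the sets of elements of $k[\Omega_i]$ that exhibit a given derivation as inner.

(c) Let $\Omega_i$ lie over $\Omega_0$. The image of $x$ in $k[\Omega_i]$ is a linear combination of $H$-orbit sums. Each orbit lies over a single point of $\Omega_0$, so an orbit of size greater than one contributes zero to $k[\Omega_0]$. Hence $H$ fixes a point of $\Omega_i$. Now apply (b).

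(d) The group $H$ has finitely many subgroups. So by (b), for all sufficiently fine $\Omega_i$, each stabilizer $H_y$ with $y\in\Omega_i$ fixes a point of $\Omega$. Thus $\eta$ vanishes on each $H_y$. The module $k[\Omega_i]$ is a direct sum of modules $k[H/H_y]$. The Shapiro isomorphism $H^1(H,k[H/H_y])\to H^1(H_y,k)$ factors through restriction to $H_y$. Hence the image of $\eta$ in $H^1(H,k[\Omega_i])$ is zero, and (a) applies.

(e) A non-zero $H$-fixed element has non-zero image in some $k[\Omega_0]$. By (c), an open subgroup would then fix a point of $\Omega$, which is impossible. For the second claim we may assume that $H$ is normal. A derivation that is zero on $H$ then takes values in $k[[\Omega]]^H=0$. ∎

### Trees

All our graphs have closed edge sets. Such a profinite graph $T$ is a *pro-$p$ tree* if
$$0\to k[[ET]]\xrightarrow{\,d_1-d_0\,}k[[VT]]\to k\to0 \tag{2.1}$$
is exact. A *one-edge $G$-tree* is a pro-$p$ tree on which $G$ acts with exactly one orbit of edges. We use the following published facts.

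* **(T1)** The fundamental group of a proper finite graph of pro-$p$ groups acts on its standard pro-$p$ tree, with that graph of groups as quotient. Conversely, a pro-$p$ group acting on a pro-$p$ tree with finite quotient is the fundamental group of the quotient graph of groups [Ri, Chapter 6, especially Theorem 6.6.1]. In particular, splittings correspond to one-edge $G$-trees with no $G$-fixed vertex.
* **(T2)** A finite $p$-group acting on a pro-$p$ tree fixes a vertex [Ri, Chapter 4].
* **(T3)** In a pro-$p$ $G$-tree with finite quotient, collapsing the components of the complement of one orbit of edges gives a one-edge $G$-tree [Ri, §§3.9–3.10].
* **(T4)** A finitely generated virtually free pro-$p$ group acts on a pro-$p$ tree with finite quotient and finite stabilizers [HZ, Theorem 1.1].

If $G$ acts on $T$, the extension (2.1) defines a class $\tau_T\in H^1(G,k[[ET]])$.

**Lemma 2.2.** *The class $\tau_T$ vanishes on $H$ if and only if $H$ fixes a vertex of $T$.*

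*Proof.* The extension splits over $H$ exactly when $k[[VT]]$ has an $H$-fixed element of augmentation $1$. Apply Lemma 2.1(c) with $\Omega_0$ a point. ∎

If $G\backslash T$ is finite, applying $\operatorname{Ext}(-,M)$ to (2.1) gives the Mayer–Vietoris sequence. It contains the exact segment
$$\operatorname{Hom}_G(k[[ET]],M)\xrightarrow{\ \phi\mapsto\phi_*\tau_T\ }H^1(G,M)\to\bigoplus_{v\in G\backslash VT}H^1(G_v,M). \tag{2.2}$$

## 3. Derivations and minimal subgroups

In this section the groups need not be finitely generated. Write $\varepsilon$ for the augmentation. The next lemma uses Higman's averaging argument [Hi]. The idea of proving that summands of the augmentation ideal are relatively projective appears in [Wi].

**Lemma 3.1.** *Let $H$ be a pro-$p$ group and $\delta:H\to k[[H]]$ a derivation. Suppose the homomorphism $\chi=\varepsilon\delta:H\to k$ is non-zero, and put $K=\ker\chi$. Then restriction $H^2(H,k)\to H^2(K,k)$ is injective.*

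*Proof.* Put $\Lambda=k[[H]]$ and $I=\ker\varepsilon$. Let $f:I\to\Lambda$ be the module homomorphism with $f(h-1)=\delta(h)$. Choose $t\in H$ with $\chi(t)=1$. The ring $\Lambda$ is local, so $f(t-1)$ is a unit. Hence
$$I=M\oplus\Lambda(t-1),\qquad M=\ker f,\qquad \Lambda(t-1)\cong\Lambda .$$
Let $\pi:I\to M$ be the projection.

Let $D:\Lambda\to\Lambda$ be the continuous linear map with $D(h)=\chi(h)h$ for $h\in H$. Then
$$D(hx)=hD(x)+\chi(h)hx\qquad(h\in H,\ x\in\Lambda).$$
The functionals $\varepsilon D$ and $\varepsilon f$ agree on the elements $h-1$, and hence on $I$. Therefore $D(M)\subseteq I$, and we can define $\partial=\pi D:M\to M$. As operators on $M$,
$$h\,\partial\,h^{-1}=\partial-\chi(h)\qquad(h\in H).$$
So $\theta=-\partial^{\,p-1}$ commutes with $K$, and
$$\sum_{i=0}^{p-1}t^i\theta t^{-i}=-\sum_{c\in k}(\partial-c)^{p-1}=\mathrm{id}_M. \tag{3.1}$$
The last equality holds because $\sum_{c\in k}c^j$ is $0$ for $0\le j<p-1$ and is $-1$ for $j=p-1$.

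The module $\Lambda$ is free over both $k[[H]]$ and $k[[K]]$. Dimension shifting therefore identifies the restriction map in the statement with
$$\operatorname{Ext}^1_{k[[H]]}(M,k)\to\operatorname{Ext}^1_{k[[K]]}(M,k).$$
Suppose an extension $0\to k\to X\to M\to0$ has a $K$-linear section $s$. Then $\sum_{i=0}^{p-1}t^i s\theta t^{-i}$ is $H$-linear, and it is a section by (3.1). This proves injectivity. ∎

**Proposition 3.2.** *Let $P$ be a pro-$p$ group that is not free, acting freely on a profinite space $Y$. Let $\delta:P\to k[[Y]]$ be a derivation. Then there is a subgroup $H\ne1$ such that $\delta(H)$ maps to zero in $k[[H\backslash Y]]$.*

*Proof.* Choose $0\neq\alpha\in H^2(P,k)$. For a chain of subgroups $H_i$ we have $H^2(\bigcap H_i,k)=\varinjlim H^2(H_i,k)$. By Zorn's lemma there is a minimal subgroup $H$ with $\alpha|_H\ne0$. Then $H\ne1$, and $\alpha$ vanishes on every subgroup of index $p$ in $H$. By Lemma 3.1, every derivation $H\to k[[H]]$ has zero augmentation.

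Since $H$ acts freely, $Y\cong H\times(H\backslash Y)$ as an $H$-space [RZ, §5.6]. A continuous function $\lambda:H\backslash Y\to k$ therefore defines an $H$-linear map
$$\phi_\lambda:k[[Y]]\to k[[H]],\qquad (h,y)\mapsto\lambda(y)h.$$
By the first paragraph, $\varepsilon\phi_\lambda\delta$ is zero on $H$. But $\varepsilon\phi_\lambda$ is the projection to $k[[H\backslash Y]]$ followed by the functional $\lambda$. These functionals separate the points of $k[[H\backslash Y]]$, and the result follows. ∎

## 4. Virtually free quotients

The following proposition takes the place of [CZ, Lemma 4.1].

**Proposition 4.1.** *Let $G$, $\Omega$ and $\xi$ be as in Theorem A, and let $U$ be an open normal subgroup of $G$. There is a normal subgroup $\widetilde U$ of $G$, contained in $U$, with the following properties. Put $Q=G/\widetilde U$ and $\overline\Omega=\widetilde U\backslash\Omega$.*

(i) *Every subgroup on which $\xi$ vanishes has finite image in $Q$.*

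(ii) *The image of $\xi$ in $H^1(G,k[[\overline\Omega]])$ is inflated from a class $\bar\xi\in H^1(Q,k[[\overline\Omega]])$ that vanishes on every finite subgroup of $Q$.*

(iii) *$U/\widetilde U$ is a free pro-$p$ group.*

*Proof.* Represent $\xi$ by a derivation $\delta$. Call a subgroup $H\le G$ *null* if $\delta(H)$ maps to zero in $k[[H\backslash\Omega]]$. Define $\widetilde U$ to be the closed normal subgroup of $G$ generated by all null subgroups contained in $U$.

(i) If $\delta$ is inner on $H$, then every subgroup of $H$ is null. In particular $H\cap U\le\widetilde U$.

(ii) Let $\bar\delta:G\to k[[\overline\Omega]]$ be the image of $\delta$. Since $\widetilde U$ acts trivially on $\overline\Omega$, the restriction of $\bar\delta$ to $\widetilde U$ is a homomorphism, and
$$\bar\delta(gug^{-1})=g\bar\delta(u)\qquad(g\in G,\ u\in\widetilde U).$$
Its kernel is therefore a closed normal subgroup of $G$. This kernel contains every null subgroup of $U$, so it equals $\widetilde U$. Hence $\bar\delta$ factors through $Q$ and defines a class $\bar\xi$.

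The point stabilizers of $Q$ on $\overline\Omega$ are the images of the groups $G_\omega$, so $\bar\xi$ vanishes on them. By Lemma 2.1(d), it vanishes on every finite subgroup of $Q$.

(iii) We have $U\cap G_\omega\le\widetilde U$ for every $\omega$, so $U/\widetilde U$ acts freely on $\overline\Omega$. Suppose that $U/\widetilde U$ is not a free pro-$p$ group. Proposition 3.2 then gives a subgroup $H$ with $\widetilde U\lneq H\le U$ such that $\bar\delta(H)$ maps to zero in
$$k[[H\backslash\overline\Omega]]=k[[H\backslash\Omega]].$$
Thus $H$ is null, so $H\le\widetilde U$. This is a contradiction. ∎

## 5. Proof of Theorem A

We need a version of the limit argument of [CZ] that requires no compatibility between the given splittings.

**Lemma 5.1.** *Let $G$ be a finitely generated pro-$p$ group. Let $T_1,T_2,\dots$ be one-edge $G$-trees, and let $E_n$ be an edge stabilizer of $T_n$. After passing to a subsequence, there is a one-edge $G$-tree $T$ with an edge stabilizer $E$ such that, for each open normal subgroup $U$ and all sufficiently large $n$,*
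$$EU=E_nU\qquad\text{and}\qquad U\backslash T\cong U\backslash T_n\ \text{ as }G\text{-graphs}.$$

*Proof.* Each $T_n$ has edge set $G/E_n$ and takes one of two forms:

* the vertex set is $G/A_n\sqcup G/B_n$, and $gE_n$ joins $gA_n$ to $gB_n$;
* the vertex set is $G/A_n$, and $gE_n$ joins $gA_n$ to $gt_nA_n$.

We may assume that the form is the same for all $n$.

Put $W_0=G$ and $W_{m+1}=\Phi(W_m)$. These are open normal subgroups, and they form a base at $1$. By a diagonal argument we may assume that, for each $m$, the images of $A_n$, $E_n$ and $B_n$ (or $t_n$) in the finite group $G/W_m$ are eventually constant. The eventual values are compatible as $m$ varies. They define $A$, $E$ and $B$ (or $t$) in $G$.

The inclusions $E_n\le A_n\cap B_n$, or $E_n\le A_n\cap t_nA_nt_n^{-1}$, pass to the limit. So the same formulas define a profinite $G$-graph $T$. For each $m$, the finite graph $\Gamma_m=W_m\backslash T$ equals $W_m\backslash T_n$ for all large $n$. In particular it is connected. It remains to prove that $T$ is a pro-$p$ tree.

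Fix $m$, and take $n$ large enough for both $m$ and $m+1$. For an open subgroup $W$, the homology sequence of (2.1) for $T_n$ contains the exact segment
$$H_1(W,k)\to k[W\backslash ET_n]\to k[W\backslash VT_n].$$
So $W/\Phi(W)=H_1(W,k)$ surjects onto $H_1(W\backslash T_n,k)$, naturally in $W$. Since $W_{m+1}=\Phi(W_m)$, it follows that the map $H_1(\Gamma_{m+1},k)\to H_1(\Gamma_m,k)$ is zero.

Now take the inverse limit of the exact sequences of finite groups
$$0\to H_1(\Gamma_m,k)\to k[E\Gamma_m]\to k[V\Gamma_m]\to k\to0.$$
The first terms have limit zero. So (2.1) is exact for $T$. ∎

*Proof of Theorem A.* By Lemma 2.1(a), there is a finite quotient $G$-set $\Omega_0$ of $\Omega$ such that the image of $\xi$ in $H^1(G,k[\Omega_0])$ does not vanish on $L$. Let $V$ be the kernel of the action on $\Omega_0$. Put $U_1=\Phi(V)$ and $U_{n+1}=\Phi(U_n)$. These open normal subgroups of $G$ form a base at $1$.

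**Step 1.** *For each $n$ there is a one-edge $G$-tree $T_n$, with an edge stabilizer $E_n$, such that:*

* $(1_n)$ *$E_n\cap V$ fixes a point of $U_n\backslash\Omega$;*
* $(2_n)$ *every subgroup on which $\xi$ vanishes fixes a vertex of $T_n$;*
* $(3_n)$ *$L$ fixes no vertex of $U_1\backslash T_n$.*

Apply Proposition 4.1 with $U=U_n$. The group $Q$ is finitely generated and virtually free. By (T4) it acts on a pro-$p$ tree $X$ with finite quotient and finite stabilizers. The class $\bar\xi$ vanishes on these stabilizers. So (2.2) gives $\bar\xi=\phi_*\tau_X$ for some homomorphism $\phi:k[[EX]]\to k[[\overline\Omega]]$.

Let $X_1,\dots,X_r$ be the one-edge trees obtained from $X$ by (T3), one for each orbit of edges. Then $k[[EX]]=\bigoplus_j k[[EX_j]]$. The collapse $X\to X_j$ induces a map of the sequences (2.1), so the $j$th component of $\tau_X$ is $\tau_{X_j}$. Writing $\phi_j$ for the components of $\phi$, we obtain
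$$\bar\xi=\sum_j(\phi_j)_*\tau_{X_j}.$$

Regard the $X_j$ as $G$-trees. Since $\widetilde U\le V$, there is a projection $\rho:k[[\overline\Omega]]\to k[\Omega_0]$. By the choice of $\Omega_0$, there is an index $j$ such that
$$\eta=(\rho\phi_j)_*\tau_{X_j}\in H^1(G,k[\Omega_0])$$
does not vanish on $L$. Put $T_n=X_j$, choose an edge $e$, and put $E_n=G_e$.

The element $x=\phi_j(e)$ is fixed by $E_n$. We have $\rho(x)\ne0$, because $e$ generates $k[[ET_n]]$ and $\eta\neq0$. By Lemma 2.1(c), the group $E_n\cap V$ fixes a point of $\overline\Omega$. This gives $(1_n)$.

Property $(2_n)$ follows from Proposition 4.1(i) and (T2).

Suppose $(3_n)$ fails. Then $L\le U_1G_v$ for some vertex $v$ of $T_n$. By Lemma 2.2 we can represent $\eta$ by a derivation $d$ that is zero on $G_v$. The restriction $d|_V$ is a homomorphism to an elementary abelian $p$-group, so $d$ is zero on $U_1=\Phi(V)$. Hence $d$ is zero on $L$, a contradiction.

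**Step 2.** Let $T$ and $E$ be given by Lemma 5.1. Below, $n$ runs over the chosen subsequence.

Since $U_1\backslash T\cong U_1\backslash T_n$ for large $n$, the group $L$ fixes no vertex of $T$. Hence neither does $G$. By (T1), $T$ gives a splitting over $E$, and this splitting satisfies (3).

If $\xi$ vanishes on $H$, then $(2_n)$ shows that $H$ fixes a vertex of every finite graph $U_m\backslash T$. So $H$ fixes a vertex of $T$. This is (2).

Finally, let $\Omega_i$ be a finite quotient of $\Omega$. Choose $m$ such that $U_m$ acts trivially on $\Omega_i$. Then choose $n\ge m$ with $EU_m=E_nU_m$. Since $U_m\le V$,
$$(E\cap V)U_m=EU_m\cap V=(E_n\cap V)U_m.$$
By $(1_n)$, this group fixes a point of $\Omega_i$. By Lemma 2.1(b), the open subgroup $E\cap V$ of $E$ fixes a point of $\Omega$. This is (1). ∎

## 6. Splittings over finite subgroups

*Proof of Corollary C.* Given the class, apply Theorem A with $\Omega=G$ and $L=G$. The point stabilizers are trivial, so $E$ is finite.

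Conversely, let $T$ be the tree of a splitting over a finite group $E$ in which all members of $\mathcal H$ are elliptic. By Lemma 2.2, the class $\tau_T\in H^1(G,k[[G/E]])$ is non-zero and vanishes on all members of $\mathcal H$.

Inducing the embedding $k\to k[E]$ to $G$ gives an embedding $\nu:k[[G/E]]\to k[[G]]$. Its cokernel has a finite filtration with factors $k[[G/E]]$. The group $G$ is infinite by (T2), so this cokernel has no non-zero invariants, by Lemma 2.1(e). Hence $\nu_*$ is injective on $H^1$, and $\nu_*\tau_T$ is the required class. ∎

A graph of groups is *reduced* if no edge group of a non-loop equals one of its vertex groups. A pro-$p$ group is *accessible* if there is a bound on the number of edges in its proper reduced decompositions with finite edge groups.

**Corollary 6.1.** *A finitely generated pro-$p$ group $G$ is accessible if and only if $H^1(G,k[[G]])$ is a finitely generated right $k[[G]]$-module.*

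*Proof.* The "if" direction is proved in [CZ, §6] and [Wk]. The converse is left open in [CZ].

Suppose $G$ is accessible, with bound $b$. Consider the reduced decompositions over finite groups whose underlying graph has the largest first Betti number. For each one, list the orders of the edge groups in non-decreasing order, and pad the list with $\infty$ to length $b$. Choose a decomposition whose list is lexicographically least. Its vertex groups are finitely generated, by the Mayer–Vietoris sequence with coefficients $k$.

Suppose a vertex group splits over a finite group $E$. The incident edge groups are elliptic by (T2). So we can refine the decomposition by one new edge, and then collapse edges until it is reduced.

* An HNN splitting increases the Betti number.
* For a splitting $A\amalg_EB$, the new edge survives. Every collapsed edge has group isomorphic to $A$ or $B$, of order greater than $|E|$. So the Betti number is unchanged and the list decreases.

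Both outcomes contradict our choice. By Corollary C, it follows that $H^1(G_v,k[[G_v]])=0$ for every vertex $v$.

As a $G_v$-module, $k[[G]]$ is a product of copies of $k[[G_v]]$. Hence $H^1(G_v,k[[G]])=0$. By (2.2), $H^1(G,k[[G]])$ is a quotient of $\bigoplus_e k[[G]]^{G_e}$. Each summand is generated as a right module by $\sum_{g\in G_e}g$. ∎

## 7. Poincaré duality groups

We use the following standard properties of a pro-$p$ $PD^m$ group $P$ (see [Se, I.4.5], [NSW, III.7] and [SW]).

* **(P1)** $P$ is finitely generated, $\operatorname{cd}P=m$, and $H_m(P,k)\cong k$. For profinite $k[[P]]$-modules $M$, we have $H^i(P,M)\cong H_{m-i}(P,M)$.
* **(P2)** Open subgroups of $P$ are $PD^m$. So is any torsion-free pro-$p$ group containing $P$ as an open subgroup. A pro-$p$ group with normal subgroup $P$ and quotient $\mathbb Z_p$ is $PD^{m+1}$.
* **(P3)** If $P'$ is a proper open subgroup, then $H_m(P',k)\to H_m(P,k)$ is zero. Subgroups of infinite index have cohomological dimension less than $m$.

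*Proof of Theorem D.* We begin with an observation.

$(*)$ *If $S_1\le G$ is $PD^{n-1}$, there is an open subgroup $G_1\ge S_1$ such that no subgroup of $G_1$ contains $S_1$ as a proper open subgroup.*

Indeed, $H_{n-1}(S_1,k)$ is the inverse limit of the groups $H_{n-1}(G_1,k)$ over open $G_1\ge S_1$. Choose $G_1$ so that $H_{n-1}(S_1,k)\to H_{n-1}(G_1,k)$ is non-zero, and apply (P2) and (P3).

Below, $W$ denotes an open normal subgroup of $G$.

**Case 1: some $S_1=S\cap W$ has infinite index in its normalizer.**

Take $G_1$ as in $(*)$. The group $N_{G_1}(S_1)/S_1$ is infinite and torsion-free, so it contains a subgroup $P/S_1\cong\mathbb Z_p$. Then $P$ is $PD^n$, and hence open in $G$.

Let $g\in G$, and suppose the map $gSg^{-1}\cap P\to P/S_1$ is non-trivial. Its source is $PD^{n-1}$ and its image is isomorphic to $\mathbb Z_p$. So its kernel has cohomological dimension at least $n-2$, and at most $n-2$ by (P3). This kernel is open in $gSg^{-1}\cap S$, which contradicts the hypothesis.

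Hence $gSg^{-1}\cap P\le S_1$ for all $g$. Let $P_0$ be the normal core of $P$. It follows that $S_0=S\cap P_0$ is normal in $G$ and that $P_0/S_0\cong\mathbb Z_p$. By Shapiro's lemma, $H^1(G/S_0,k[[G/S_0]])\cong k$. So $G/S_0$ splits over a finite subgroup, by Corollary C. The action of $G$ on the corresponding tree gives the required splitting.

**Case 2: $S$ has finite index in every $N_G(S\cap W)$.**

These normalizers form a directed family. Let $K$ be their union. Applying $(*)$ to $S$ gives an open subgroup $G_1$ with $K\cap G_1=S$. So $Z=K/S$ is a finite $S$-invariant subset of $G/S$.

If $S\cap gSg^{-1}$ is open in $S$, then it contains some $S\cap W$, and so $g^{-1}(S\cap W)g\le S\cap W$. Comparing orders in finite quotients gives equality, so $g\in K$. Therefore, for $y\in G/S$ outside $Z$, the stabilizer $S_y$ has infinite index in $S$. By (P3) and the hypothesis, $\operatorname{cd}S_y<n-2$.

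We claim that
$$H^1\big(S,\;k[[G/S]]/k[Z]\big)=0. \tag{7.1}$$
By (P1), this group is isomorphic to $H_{n-2}(S,k[[G/S]]/k[Z])$. The Pontryagin dual of the latter is $\varinjlim H^{n-2}(S,C(Y,k))$. Here $Y$ runs over the $S$-invariant clopen subsets of $G/S$ disjoint from $Z$, and $C(Y,k)$ is the discrete module of continuous functions.

For $y\in Y$, Shapiro's lemma gives
$$H^{n-2}(S,C(Sy,k))=H^{n-2}(S_y,k)=0.$$
Cohomology commutes with direct limits of discrete modules. So any class in $H^{n-2}(S,C(Y,k))$ becomes zero on an invariant clopen neighbourhood of each orbit. By compactness, it is zero on every part of a finite invariant clopen partition of $Y$. Hence it is zero, and (7.1) follows.

By duality and Shapiro's lemma,
$$H^1(G,k[[G/S]])\cong H_{n-1}(S,k)\cong k.$$
Let $\xi$ be a generator. By (7.1), $\xi|_S$ comes from the finite module $k[Z]$. So $\xi$ vanishes on $S\cap W$ for some $W$. Since $S$ has infinite index in $G$, Lemma 2.1(e) gives $\xi|_W\neq0$.

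Put $\Omega=G/S\times G/W$, and define
$$\iota:k[[G/S]]\to k[[\Omega]],\qquad \iota(y)=\sum_{z\in G/W}(y,z).$$
This map is $G$-linear and has a $W$-linear retraction, so $\iota_*\xi\ne0$. The point stabilizers of $\Omega$ are the conjugates of $S\cap W$, and $\iota_*\xi$ vanishes on them. By Theorem A, after conjugation, $G$ splits over a subgroup $E$ such that $E\cap S$ is open in $E$.

It remains to show that $E\cap S$ is open in $S$. The group $E$ has infinite index in $G$. By Lemmas 2.1(e) and 2.2, no vertex group is open. So the vertex groups have cohomological dimension less than $n$. The Mayer–Vietoris sequence then gives a surjection $H^{n-1}(E,k)\to H^n(G,k)\ne0$. Therefore $\operatorname{cd}(E\cap S)=\operatorname{cd}E\ge n-1$, and (P3) finishes the proof. ∎

**Remark 7.1.** In [CaZ, Example 5.2], $G$ is a torsion-free open pro-$p$ subgroup of $\mathrm{SL}_2(\mathbb Z_p)$ and $S$ is its upper triangular subgroup. These groups are $PD^3$ and $PD^2$ respectively, and $G$ does not split.

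For $g\in G\setminus S$, the group $S\cap gSg^{-1}$ is the stabilizer in $G$ of two distinct points of $\mathbb P^1(\mathbb Q_p)$. It is open in a split torus, so its cohomological dimension is $1=n-2$. The example therefore does not contradict Theorem D. Since $H^1(G,k[[G/S]])\neq0$, it does show that the vanishing hypothesis in Corollary B cannot be omitted.

## References

* [CaZ] I. Castellano, P. Zalesskii, *A pro-p version of Sela's accessibility and Poincaré duality pro-p groups*, Groups Geom. Dyn. 18 (2024), 1349–1368. Numbering follows arXiv:2206.01569.
* [CZ] Z. Chatzidakis, P. Zalesskii, *Pro-p groups acting on trees with finitely many maximal vertex stabilizers up to conjugation*, arXiv:2007.06867.
* [Hi] D. G. Higman, *Modules with a group of operators*, Duke Math. J. 21 (1954).
* [HZ] W. Herfort, P. Zalesskii, *Virtually free pro-p groups*, Publ. Math. IHÉS 118 (2013), 193–211.
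* [Ko] A. A. Korenev, *Pro-p groups with a finite number of ends*, Math. Notes 76 (2004).
* [KR] P. H. Kropholler, M. A. Roller, *Splittings of Poincaré duality groups*, Math. Z. 197 (1988).
* [NS] G. Niblo, M. Sageev, *The Kropholler conjecture*, in: Guido's Book of Conjectures, L'Enseignement Mathématique, 2008.
* [NSW] J. Neukirch, A. Schmidt, K. Wingberg, *Cohomology of Number Fields*, 2nd ed., Springer, 2008.
* [Ri] L. Ribes, *Profinite Graphs and Groups*, Springer, 2017.
* [RZ] L. Ribes, P. Zalesskii, *Profinite Groups*, 2nd ed., Springer, 2010.
* [Se] J-P. Serre, *Galois Cohomology*, Springer, 1997.
* [St] J. Stallings, *Group Theory and Three-Dimensional Manifolds*, Yale University Press, 1971.
* [Sw] G. A. Swarup, *Relative version of a theorem of Stallings*, J. Pure Appl. Algebra 11 (1977).
* [SW] P. Symonds, Th. Weigel, *Cohomology of p-adic analytic groups*, in: New Horizons in Pro-p Groups, Birkhäuser, 2000.
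* [We] Th. Weigel, *The projective dimension of profinite modules for pro-p groups*, arXiv:1303.5872.
* [Wi] K. Wingberg, *On the theory of ends of a pro-p group*, arXiv:1305.0634.
* [Wk] G. Wilkes, *A sufficient condition for accessibility of pro-p groups*, arXiv:2007.07681.
* [WZ] Th. Weigel, P. Zalesskii, *Virtually free pro-p products*, arXiv:1305.4887.
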